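\documentclass{amsart}
\usepackage{amssymb}
\usepackage{url}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\osc}{osc}

\title{Circle Squaring with Nineteen Pieces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a closed disk can be partitioned into nineteen Lebesgue measurable pieces which can be rearranged by isometries to form a closed square. If the square is half-open, then seventeen pieces suffice, and they are moved by translations alone. The best previous bound, announced by Marks and Unger, was $9216$ pieces. We also show that four translations never suffice. The improvement comes from an explicit flow on the torus which is small enough to be realized using only one translation for each of its generators.
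\end{abstract}

\maketitle

\section{Introduction}

\subsection{Circle squaring}

Two sets $A,B\subseteq\R^2$ are \emph{equidecomposable with $n$ pieces} if there are a partition $A_1,\ldots,A_n$ of $A$ and isometries $\rho_1,\ldots,\rho_n$ such that the sets $\rho_i(A_i)$ partition $B$. We allow empty pieces. Tarski asked in 1925 whether a disk is equidecomposable with a square, and Laczkovich \cite{L} proved that it is, even by translations.

Two ways of asking how simple such an equidecomposition can be have been studied since. The first concerns the regularity of the pieces. Grabowski, M\'ath\'e and Pikhurko \cite{GMP} made them measurable, Marks and Unger \cite{MU} made them Borel, and M\'ath\'e, Noel and Pikhurko \cite{MNP} made them Jordan measurable. Recently Unger, Varadarajan and Weilacher \cite{UVW} reached $\mathbf{\Delta}^0_2$ pieces, which is optimal in the Borel hierarchy.

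The second concerns the number of pieces, and here the known bounds have been far from the truth. Laczkovich's rough estimate was $10^{40}$. Marks and Unger \cite{MUnew} found a much more efficient proof, and the best bound we know of is their announced $9216$, for a closed disk and a closed square using translations \cite{Mtalk}. Computer experiments of Marks suggested that $22$ pieces might be enough, and he guessed that fewer than $20$ are \cite{N}. Our main result brings the number below twenty.

\begin{theorem}\label{thm:closed}
A closed disk and a closed square of the same area are equidecomposable with $19$ Lebesgue measurable pieces.
\end{theorem}

Two of these pieces are line segments, which are needed only to supply two edges of the square. The other seventeen are translated.

\begin{theorem}\label{thm:half}
A closed disk and a half-open square $[0,s)^2$ of the same area are equidecomposable by translations with $17$ Lebesgue measurable pieces.
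\end{theorem}

The intervals $[0,s)$ and $[0,s]$ are equidecomposable by translations with three Borel pieces, by shifting along one orbit of an irrational rotation. So if one insists on both translations and a closed square, Theorem \ref{thm:half} gives $17\cdot 3^2=153$ measurable pieces.

The earlier lower bounds known to us are three pieces for isometries and four for translations. We improve the second.

\begin{theorem}\label{thm:lower}
A disk and a square are not equidecomposable by translations with four pieces, whichever of their boundary points are included and whether or not the pieces are measurable.
\end{theorem}

Thus the least number of pieces in Theorem \ref{thm:half} lies between $5$ and $17$. Our proof uses the axiom of choice on a null set, and we do not obtain Borel pieces.

\begin{question}
What is the least number of pieces in Theorem \ref{thm:half}? Does it change if the pieces must be Borel, or $\mathbf{\Delta}^0_2$?
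\end{question}

\subsection{Small flows on the torus}

For the rest of the paper we fix the scale
\[
A=\{z\in\R^2: |z|\le R\},\qquad B=[-7,7)^2,\qquad R^2=196/\pi=62.388\ldots,
\]
so that $R=7.898\ldots$. For $z\in\T^2=\R^2/\Z^2$ let
\[
g(z)=|A\cap(z+\Z^2)|-196 .
\]
Every coset of $\Z^2$ has exactly $196$ points in $B$, so $g$ measures the failure of $A$ and $B$ to be equidecomposable by integer translations. The analytic part of our proof corrects this failure with four more translations.

\begin{theorem}\label{thm:flow}
There are $\alpha,\beta,\gamma\in(0,1)$, with $\alpha$ and $\gamma$ irrational, such that for
\[
t_0=(0,3/8),\quad t_1=(0,\alpha/8),\quad t_2=(0,\beta/8),\quad t_3=(\gamma,0)
\]
there are Borel functions $f_0,\ldots,f_3:\T^2\to(0,\infty)$ satisfying
\[
\sum_{i=0}^3\big(f_i(z)-f_i(z-t_i)\big)=g(z)\quad\text{for all }z,\qquad\text{and}\qquad\sum_{i=0}^3\sup f_i<39 .
\]
\end{theorem}

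The use of flows in circle squaring is due to Marks and Unger \cite{MU}. Treating vertical lines by one-dimensional discrepancy estimates, and their averages by a cohomological equation, goes back to Laczkovich \cite{L}.

Our saving comes from the way the flow is turned into a matching. We never allow a point to be matched to an arbitrary nearby point of its orbit. Instead the flow is shared among $49$ parallel channels, each of which then carries less than $4/5$ of a point. The sharing is done by thirteen integer translations. This gives a fractional perfect matching, which a theorem of Bowen, Kun and Sabok \cite{BKS} rounds without adding translations. No computer search is involved, and the numerical inequalities below can be checked with a calculator.

\subsection{Outline of the paper}

Section \ref{sec:prelim} lists the seventeen translations and reduces Theorems \ref{thm:closed} and \ref{thm:half} to the existence of a suitable fractional matching. Section \ref{sec:flow} proves Theorem \ref{thm:flow}. Section \ref{sec:grid} solves a routing problem in a $7\times7$ grid, and Section \ref{sec:lift} combines these two ingredients to build the fractional matching. Section \ref{sec:lower} proves Theorem \ref{thm:lower}.

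\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

We write $\|x\|$ for the distance from $x$ to $\Z$, and $\osc\varphi=\sup\varphi-\inf\varphi$. We set $c(x)=\sqrt{R^2-x^2}$ for $|x|\le R$ and $c(x)=0$ otherwise. Our translations are the elements of $\mathcal T=K\cup U\cup V$, where
\[
K=\{-7,0,7\}^2,\qquad U=\{(\pm1,0),(0,\pm1)\},\qquad V=\{t_0,t_1,t_2,t_3\}.
\]
There are $9+4+4=17$ of them. Let $\Gamma$ be the group they generate.

\subsection{Fractional matchings and equidecompositions}

Consider the bipartite graph on the disjoint union $A\sqcup B$ in which $z\in A$ is joined to $z+t\in B$ for $t\in\mathcal T$. A perfect matching in this graph is an equidecomposition by translations with $17$ pieces. A \emph{fractional perfect matching} $\tau$ gives the edges non-negative weights which sum to $1$ at every vertex. Let $H_\tau$ be the subgraph of edges of positive weight. Sections \ref{sec:flow}--\ref{sec:lift} prove the following.

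\begin{theorem}\label{thm:frac}
There is a Borel fractional perfect matching $\tau$ such that every component of $H_\tau$ is a single edge or has at least quadratic growth. Every point of $A\cap B$, viewed as a vertex of $A$, lies in an infinite component.
\end{theorem}

A \emph{graphing} is a measure preserving Borel graph on a standard probability space. We use the following result.

\begin{theorem}[{\cite[Theorem 1.1 and Proposition 2.1]{BKS}}]\label{thm:bks}
Let $H$ be a locally finite hyperfinite bipartite graphing in which almost every component has superlinear growth. If $H$ has a measurable fractional perfect matching which is positive on every edge, then it has a measurable matching covering almost every vertex.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:half}]
With normalized Lebesgue measure, $H_\tau$ is a graphing, and it is hyperfinite because $\Gamma$ is abelian. Its single edge components are already matched. Theorem \ref{thm:bks} gives a measurable perfect matching of the other components, outside a null union of components. The existence of $\tau$ implies Hall's condition for finite sets on both sides, so the Hall--Rado theorem matches the components which remain.
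\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:closed}]
The closed square is the disjoint union of $B$ with $E_1=\{7\}\times[-7,7]$ and $E_2=[-7,7)\times\{7\}$. Choose parallel segments $\Sigma_1,\Sigma_2\subseteq A\cap B$ congruent to $E_1,E_2$. Since $\Gamma$ is countable, we may arrange that they are not parallel to a non-zero element of $\Gamma$, and that their lines do not differ by an element of $\Gamma$. Then $\Sigma=\Sigma_1\cup\Sigma_2$ meets each coset of $\Gamma$ at most once.

Let $z\in\Sigma$, viewed as a vertex of $A$. We claim that $H_\tau-z$ satisfies Hall's condition. This is clear for finite subsets of $A$. If $F\subseteq B$ is finite, then its neighborhood $N(F)$ has at least $|F|$ elements, and equality forces $F\cup N(F)$ to be a union of components. The component of $z$ is infinite, so $|N(F)|>|F|$ whenever $z\in N(F)$. This proves the claim.

We can therefore change the matching from Theorem \ref{thm:half} on the null set $\Sigma+\Gamma$ so that it matches $A\setminus\Sigma$ with $B$. The last two pieces are $\Sigma_1$ and $\Sigma_2$, which are moved onto $E_1$ and $E_2$.
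\end{proof}

\section{Flows on the torus}\label{sec:flow}

For a function $\varphi$ on $\T=\R/\Z$ we write
\[
\nabla_x\varphi(y)=\varphi(y)-\varphi(y-x),\qquad S^x_m\varphi(y)=\sum_{0\le j<m}\varphi(y-jx).
\]
An \emph{arc} is a closed arc $I\subseteq\T$ of length $|I|<1$, possibly a point.

\subsection{The vertical direction}

The first lemma is an estimate of Denjoy--Koksma type.

\begin{lemma}\label{lem:lattice}
Let $x_j=j/n+e_j$ for $0\le j<n$, where the $e_j$ lie in an interval of length $\varepsilon/n$ with $\varepsilon<1$. Then the numbers of $x_j$ in two arcs of the same length differ by at most $3$.
\end{lemma}

\begin{proof}
An arc of length $\lambda$ contains between $n\lambda-1-\varepsilon$ and $n\lambda+1+\varepsilon$ of the points. This range contains at most four integers.
\end{proof}

\begin{lemma}\label{lem:two}
There are $\alpha,\beta\in(0,1)$, with $\alpha$ irrational, and constants with $C_1+C_2<4.8$, such that for every arc $I$ there are $u_i:\T\to[0,C_i]$ with
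\[
\one_I-|I|=\nabla_\alpha u_1+\nabla_\beta u_2 .
\]
The values $u_i(y)$ are Borel functions of $(I,y)$.
\end{lemma}

\begin{proof}
We define reduced fractions $\theta_n=p_n/Q_n$ with consecutive denominators coprime. Start with $\theta_1=1/5$ and $\theta_2=11/89$. For $n\ge2$, let $Q_{n+1}$ be the unique integer in $(2Q_{n-1}Q_n,\,3Q_{n-1}Q_n]$ with
\[
Q_{n+1}\equiv1\pmod{Q_n},\qquad p_{n-1}Q_{n+1}\equiv-1\pmod{Q_{n-1}},
\]
and put $\theta_{n+1}=\theta_{n-1}+1/(Q_{n-1}Q_{n+1})$. This fraction has denominator $Q_{n+1}$ in lowest terms. For instance $Q_3=1069$.

Let $\alpha$ and $\beta$ be the limits of the odd and even terms. Put $\omega_n=\alpha$ for odd $n$ and $\omega_n=\beta$ for even $n$. Then
\begin{equation}\label{eq:approx}
0<\omega_n-\theta_n<\frac{1.01}{Q_nQ_{n+2}},
\end{equation}
which shows that $\alpha$ is irrational. Define $\varphi_0=\one_I$ and
\[
\varphi_n=\frac1{Q_n}S^{\omega_n}_{Q_n}\varphi_{n-1},\qquad v_n=\frac1{Q_n}\sum_{0\le m<Q_n}S^{\omega_n}_m\varphi_{n-1}.
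\]
Then $\nabla_{\omega_n}v_n=\varphi_{n-1}-\varphi_n$. We will bound $\osc v_n$ independently of $I$. To begin with, $\osc v_1\le(0+1+2+3+4)/5=2$.

Fix $n\ge1$. Call a positive integer $L$ \emph{good} if there is an integer $P$ coprime to $L$ with
\begin{equation}\label{eq:good}
0.505\,\frac{L}{Q_{n+1}}+(L-1)\,|LQ_n\omega_{n+1}-P|<1 .
\end{equation}
Suppose $L$ is good. For $0\le i<Q_n$ and $0\le j<L$, the points $i\theta_n+jP/(LQ_n)$ run through all multiples of $1/(LQ_n)$ in $\T$. By \eqref{eq:approx} and \eqref{eq:good}, Lemma \ref{lem:lattice} applies to their perturbations $i\omega_n+j\omega_{n+1}$. Thus $\osc\big(S^{\omega_{n+1}}_LS^{\omega_n}_{Q_n}\one_I\big)\le3$. Our operators commute, and averaging translates does not increase oscillation, so $\osc(S_L^{\omega_{n+1}}\varphi_n)\le3/Q_n$. Consequently, if each $m<Q_{n+1}$ is written as a sum of good numbers, and the average number of summands is $\bar b$, then
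\[
\osc v_{n+1}\le 3\bar b/Q_n .
\]

For $n=1$ we have $5\theta_2=55/89$. The Fibonacci numbers $L=1,2,3,5,\ldots,55$ are good, with $P$ the preceding Fibonacci number, because the two terms of \eqref{eq:good} are less than $0.32$ and $0.61$. The greedy Fibonacci expansions of $0,\ldots,88$ have $235$ summands in total. Hence $\osc v_2\le 3\cdot235/(5\cdot89)<1.585$.

For $n\ge2$ write $Q_{n+1}=1+\ell Q_n$, so that $\ell<3Q_{n-1}$. We claim that $1$, $Q_{n-1}$ and $\ell Q_{n-1}$ are good. Each of them has $L/Q_{n+1}\le Q_{n-1}/Q_n\le0.1$, which settles $L=1$ and bounds the first term of \eqref{eq:good} in the other cases.
\begin{itemize}
\item For $L=Q_{n-1}$ take $P=p_{n-1}Q_n$. Since $\omega_{n+1}=\omega_{n-1}$, the second term of \eqref{eq:good} is at most $1.01\,Q_{n-1}Q_n/Q_{n+1}<0.505$.
\item For $L=\ell Q_{n-1}$ take $P=p_{n-1}\ell Q_n+1$. This is $1$ modulo $\ell$ and $-p_{n-1}$ modulo $Q_{n-1}$, so it is coprime to $L$. We have $LQ_n\theta_{n+1}=P-1/Q_{n+1}$, and $0<LQ_n(\omega_{n+1}-\theta_{n+1})<1/Q_{n+1}$ by \eqref{eq:approx}. So the second term is at most $L/Q_{n+1}\le0.1$.
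\end{itemize}
Expanding $m$ greedily in these three numbers gives
\[
\bar b\le \frac{Q_n}{2Q_{n-1}}+\frac\ell2+\frac{Q_{n-1}}2,\qquad\text{so}\qquad \osc v_{n+1}\le\frac{3}{2Q_{n-1}}+\frac{6Q_{n-1}}{Q_n}.
\]
This bound is less than $0.638$ for $n=2$ and less than $0.517$ for $n=3$. Its sum over $n\ge4$ is less than $0.04$, since $Q_{n-1}/Q_n<1/(2Q_{n-2})$. All our bounds together sum to at most $4.78$.

Finally, $\varphi_n$ has mean $|I|$ and oscillation at most $3/Q_n$, so $\varphi_n\to|I|$ uniformly. Let $u_1$ and $u_2$ be the sums of $v_n-\min v_n$ over odd and even $n$. Each term is a semialgebraic function of $y$ and the endpoints of $I$, so the sums are Borel.
\end{proof}

One rational step divides the cost of Lemma \ref{lem:two} by eight.

\begin{lemma}\label{lem:three}
There are constants with $D_0+D_1+D_2<1.6$ such that for every arc $I$ there are $w_i:\T\to[0,D_i]$, Borel in $(I,y)$, with
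\[
\one_I-|I|=\nabla_{3/8}w_0+\nabla_{\alpha/8}w_1+\nabla_{\beta/8}w_2 .
\]
\end{lemma}

\begin{proof}
Let
\[
w_0(y)=\frac12+\sum_{j=0}^7\frac{7-2j}{16}\,\one_I(y-3j/8).
\]
In the cyclic order of the points $y-3j/8$, the numerators are $7,1,-5,5,-1,-7,3,-3$. Their partial sums are $7,8,3,8,7,0,3,0$, so the sum over any cyclic interval lies in $[-8,8]$. Hence $0\le w_0\le1$.

We have $\nabla_{3/8}w_0=\one_I-\frac18S^{1/8}_8\one_I$. Moreover $\frac18S_8^{1/8}\one_I(y)-|I|=\frac18\big(\one_{I'}(8y)-|I'|\big)$ for an arc $I'$. Apply Lemma \ref{lem:two} to $I'$, and put $w_i(y)=u_i(8y)/8$ for $i=1,2$.
\end{proof}

\subsection{The horizontal direction}

Let $\gamma=(\sqrt5-1)/2$, and let
\[
G(x)=\int_0^1g(x,y)\,dy=\sum_{k\in\Z}2c(x+k)-196 .
\]

\begin{lemma}\label{lem:hor}
There is a continuous $h:\T\to[0,13.1]$ with $\nabla_\gamma h=G$.
\end{lemma}

\begin{proof}
The function $G$ is continuous and has mean zero. Its other Fourier coefficients are $\widehat G(k)=RJ_1(2\pi Rk)/k$, where $J_1$ is the Bessel function. We have $J_1(s)^2\le2/(\pi\sqrt{s^2-1})$ for $s>1$ by \cite[\S13.74]{W}, so $|\widehat G(k)|\le0.9|k|^{-3/2}$. Hence the series
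\[
\sum_{k\ne0}\frac{\widehat G(k)e^{2\pi ikx}}{1-e^{-2\pi ik\gamma}}
\]
gives a solution bounded in absolute value by $1.8S$, where
\[
S=\sum_{k\ge1}\frac{k^{-3/2}}{2\sin(\pi\|k\gamma\|)} .
\]
It suffices to show that $S<3.63$, since we may then add a constant. The first twelve terms of $S$ are at most
\[
.537,\ .262,\ .218,\ .063,\ .161,\ .043,\ .032,\ .127,\ .019,\ .030,\ .024,\ .013,
\]
with sum less than $1.53$.

We split the remaining terms into blocks $F_n\le k<F_{n+1}$ for $n\ge7$, where $F_7=13$, $F_8=21,\ldots$ are the Fibonacci numbers. Recall that $\|F_n\gamma\|=\gamma^n$, and that $\|k\gamma\|\ge\gamma^n$ for $0<k<F_{n+1}$. So the $F_{n-1}$ points $k\gamma$ of a block are separated by $s=\gamma^{n-2}$, and the one nearest to $0$ is at distance $\gamma^2s$. Their distances from $0$, in increasing order, are therefore at least
\[
\gamma^2s,\quad \gamma s,\quad(1+\gamma^2)s,\quad(1+\gamma)s,\quad(2+\gamma^2)s,\ \ldots.
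\]
We use the elementary inequalities
\[
\frac1{2\sin\pi x}\le\frac1{2\pi x}+0.182\quad(0<x\le\tfrac12),\qquad
\sum_{0\le j<J}\Big(\frac1{j+\gamma^2}+\frac1{j+\gamma}\Big)\le4.24+2\log J .
\]
For $n\ge7$ we have $J=\lceil F_{n-1}/2\rceil\le F_n/3$, $1/(2\pi s)\le0.137F_n$ and $F_{n-1}\le0.62F_n$. It follows that the block contributes at most $F_n^{-1/2}(0.28\log F_n+0.4)$. This expression decreases in $F_n$, and $F_{7+i}\ge12.9\gamma^{-i}$. So the blocks contribute at most
\[
\frac1{\sqrt{12.9}}\left(\frac{0.28\log12.9+0.4}{1-\sqrt\gamma}+\frac{0.28\sqrt\gamma\,\log(1/\gamma)}{(1-\sqrt\gamma)^2}\right)<2.1 .\qedhere
\]
\end{proof}

\subsection{Combining the two directions}

\begin{proof}[Proof of Theorem \ref{thm:flow}]
Fix $x$. Since $2R<16$, at most $16$ of the vertical lines through the points $(x+k,0)$, $k\in\Z$, meet $A$. On each such line, the number of points of $A$ whose second coordinate lies in $y+\Z$ is a constant plus $\one_I(y)$, for some arc $I$. So $g(x,\cdot)-G(x)$ is a sum of at most $16$ functions $\one_I-|I|$.

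Let $f_0,f_1,f_2$ be the corresponding sums of the functions from Lemma \ref{lem:three}, and let $f_3(x,y)=h(x)$. These satisfy the required equation, and their suprema sum to at most $16\cdot1.6+13.1=38.7$. Adding a small constant to each makes them positive.
\end{proof}

\section{Routing in a grid}\label{sec:grid}

\subsection{Cells and charges}

A \emph{cell} is a coset $p$ of $7\Z^2$ in $\R^2$. Let $O$ be its point in $[-7/2,7/2)^2$, and let $a,b$ be the absolute values of the coordinates of $O$. We name the points of $p$ by the absolute values of their coordinates. Here $7-a$ and $7+a$ denote the two coordinates at distance $7$ from that of $O$, the first being the one in $[-7,7)$, and similarly for $b$. The four points of $p\cap B$ are
\[
O=(a,b),\quad X=(7-a,b),\quad Y=(a,7-b),\quad W=(7-a,7-b).
\]
The first three lie in $A$, because $7^2+(7/2)^2<R^2$. We call $p$ \emph{short} if $W\notin A$.

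The points of $p$ in $A\setminus B$ are of two kinds. Those of the form $(7+a,b)$ or $(a,7+b)$ are called \emph{sources}. Those of the form $(7+a,7-b)$ or $(7-a,7+b)$ are called \emph{tips}.

Any two points of $p\cap B$ differ by an element of $K$. A source $(7+a,b)$ differs by elements of $K$ from $O$ and $Y$, which we call its \emph{outlets}. The outlets of a source $(a,7+b)$ are $O$ and $X$.

We match the tips at once. A tip $(7+a,7-b)$ has $a<0.09$ and $7-b\le c(7)=3.659\ldots$. We move it horizontally by one unit into $B$. It lands on the point $W$ of a cell with parameters $(1-a,b)$, and we call this point \emph{filled}. The other tips are moved vertically in the same way. A cell with a filled point has no source or tip, since $1-a>R-7$. Moreover:
\begin{equation}\label{eq:filled}
\parbox{0.82\textwidth}{A cell within distance $1$, along an axis, of a cell with a filled point is not short.}
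\end{equation}
This follows from $7^2+c(7)^2=R^2$ and $6.09^2+4.66^2<R^2$.

The \emph{charge} $\chi(p)$ is the number of sources and filled points in $p$, minus $1$ if $p$ is short. We call $p$ \emph{positive} or \emph{negative} according to the sign of its charge.

A coset $(u,v)+\Z^2$, with $u,v\in[0,1)$, splits into the $49$ cells of the points $(u+i,v+j)$, $0\le i,j\le6$. We view them as a $7\times7$ \emph{grid}, without identifying opposite sides. Its charges sum to $g(u,v)$. The cells with $1\le i,j\le5$ are \emph{interior}, and the others are \emph{boundary} cells.

Deleting the middle row and column leaves four \emph{quadrants}. Within a quadrant we count the indices from its corner of the grid. Then the cell $(i,j)$ has parameters $(a_0+i,b_0+j)$, where $a_0\in\{u,1-u\}$ and $b_0\in\{v,1-v\}$. Cells of the middle row have $b\ge3$, and cells of the middle column have $a\ge3$.

\begin{lemma}\label{lem:charges}
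All charges lie in $\{-1,0,1\}$, and the following hold.
\begin{enumerate}
\item A positive cell is the midpoint of a side of the grid, or is one of $(0,0)$, $(0,2)$, $(2,0)$ in some quadrant. There are at most $8$ positive cells.
\item A negative cell is one of $(0,0)$, $(0,1)$, $(0,2)$, $(1,0)$, $(2,0)$, $(1,1)$ in some quadrant. There are at most $3$ in each quadrant and at most $11$ in all. The cells $(0,0)$ and $(1,1)$ of a quadrant are not both negative.
\item A negative cell has no source. If $(0,j)$ is negative, then $(0,j+1)$ has no source, and symmetrically for $(i,0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Interior cells have $a,b\ge1>R-7$, so they have no sources. They also have no filled points. Since $5^2+6^2<R^2$, only $(1,1)$ can be short, and this requires $a_0+b_0<0.87$.

A corner cell is always short and has at most two sources. It is negative exactly when it has none, and then $a_0,b_0>0.83$.

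Now consider a non-corner cell of the first or last column, so $a\le1\le b$. It has a source exactly when $b\le c(7+a)$, and it is short exactly when $b<7-c(7-a)$. By concavity, $c(7+a)+c(7-a)$ decreases on $[0,R-7]$. It equals $7$ at $a_*=0.477\ldots$, where $c(7+a_*)=b_*=2.545\ldots$. Hence a negative cell has $a>a_*$ and $b<b_*$. A cell which has a source and is not short has $a\le a_*$ and $b\ge b_*$. The first and last rows are symmetric. This gives the range of $\chi$, the positions in (1) and (2), and (3).

Each non-corner positive cell coming from the first or last column is due to a source or tip $(x,y)$ with
\[
|x|=7+a,\qquad a\le a_*,\qquad 7-c(7-a)\le|y|\le c(7+a).
\]
At most one of these two columns has $a<1/2$, and the interval for $|y|$ has length at most $2c(7)-7<1$. So there are at most two such points. Adding two for the rows and four for the corners proves (1).

For (2), we have the following necessary conditions for a cell to be negative, together with their mirror images:
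\[
\begin{array}{ll}
(0,0):\ a_0,b_0>0.83, & (0,1):\ a_0>0.64,\\[2pt]
(0,2):\ a_0>0.47,\ b_0<0.55,\qquad & (1,1):\ a_0+b_0<0.87 .
\end{array}
\]
The condition for $(0,1)$ comes from $(7+a_0)^2+2^2>R^2$. So at most one cell is negative in each of the pairs $\{(0,0),(1,1)\}$, $\{(0,2),(1,0)\}$ and $\{(2,0),(0,1)\}$. Some quadrant has $a_0,b_0\le1/2$. There only $(0,2)$, $(2,0)$ and $(1,1)$ can be negative, and not all three are. This gives the total of $11$.
\end{proof}

\subsection{Equalizing the charges}\label{subsec:steps}

Fix a grid, and put $\sigma=g(u,v)/49$. By Lemma \ref{lem:charges},
\[
-11/49\le\sigma\le8/49 .
\]
We construct a non-negative flow on the directed edges between adjacent cells whose \emph{divergence}, meaning outflow minus inflow, is $\chi(p)-\sigma$ at every cell $p$. We call it the \emph{grid flow}. It is a sum of flows built in three steps. The rules are applied in every quadrant, together with their mirror images. The \emph{inward neighbor} of a non-corner boundary cell is its unique interior neighbor.

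\smallskip
\emph{Step 1: shares.} Every non-corner boundary cell receives $\sigma$ from its inward neighbor. Every corner receives $\sigma$ from $(1,1)$, through one of its two neighbors. If $\sigma<0$, these flows have size $|\sigma|$ and run in the opposite direction.

\smallskip
\emph{Step 2: boundary charges.} If a positive corner has a negative neighbor, it sends one unit to one such neighbor, and both cells are regarded as uncharged from now on. The remaining charges are treated as follows.
\begin{itemize}
\item A positive non-corner cell sends $1$ to its inward neighbor.
\item A positive corner sends $1/2$ to $(1,1)$ through each of $(0,1)$ and $(1,0)$.
\item A negative corner receives $1/2$ from $(1,1)$ through each of $(0,1)$ and $(1,0)$.
\item A negative cell $(0,1)$ receives $1/4$ from $(1,1)$, and $3/4$ from $(1,2)$ through $(0,2)$.
\item A negative cell $(0,2)$ receives $1$ from $(1,2)$.
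\end{itemize}

\smallskip
\emph{Step 3: the interior.} Let $D$ be the $5\times5$ grid of interior cells. Each $q\in D$ is now responsible for $m(q)$ shares, including its own. Here $m(q)$ is $4$ at the corners of $D$, $2$ on the rest of its outer ring, and $1$ elsewhere.

Let $s_0(q)$ be the positive charge sent to $q$ in Step 2. Let $d_0(q)$ be the amount which $q$ sends to negative cells in Step 2, plus $1$ if $q$ is itself negative. Define the \emph{supply} and \emph{demand}
\[
s(q)=s_0(q)+m(q)\max(-\sigma,0),\qquad d(q)=d_0(q)+m(q)\max(\sigma,0).
\]
We extend these functions additively to subsets of $D$. The last step is to add the flow given by the next lemma.

\begin{lemma}\label{lem:interior}
There is a flow in $D$ with divergence $s-d$ such that, at every $q\in D$, the sum of $s(q)$ and the inflow is at most $11/5$.
\end{lemma}

\begin{proof}
Put $P=s_0(D)\le8$ and $N=d_0(D)\le11$. Then $49\sigma=P-N$, so $s(D)=d(D)=\max(P,N)\le11$.

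Both $s_0$ and $d_0$ vanish off the outer ring of $D$, and $s_0\le1$. By Lemma \ref{lem:charges}(2), $d_0\le3/2$ at $(1,1)$ and $d_0\le7/4$ at $(1,2)$ and $(2,1)$. The sum of $d_0$ over these three cells is at most $3$, and $d_0$ vanishes on the middle row and column. In particular, every single cell satisfies
\begin{equation}\label{eq:single}
s(q),\,d(q)\le\max\left(1+\tfrac{44}{49},\ \tfrac32+\tfrac{32}{49},\ \tfrac74+\tfrac{16}{49}\right)<\tfrac{11}5 .
\end{equation}

By the max-flow min-cut theorem with vertex capacities, it suffices to prove
\[
s(E\cup Z)-d(E)\le\tfrac{11}5|Z|
\]
for every partition $D=E\sqcup Z\sqcup E'$ with no edge between $E$ and $E'$. The left side also equals $d(E'\cup Z)-s(E')$. The inequality is clear if $|Z|\ge5$, so suppose $|Z|\le4$.

The rows and columns which miss $Z$ form a connected set, and so lie in one of $E,E'$. Call the other one $C$. Every row or column which meets $C$ also meets $Z$. It is enough to show that $T=C\cup Z$ satisfies $s(T),d(T)\le\frac{11}5|Z|$.

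By \eqref{eq:single} we may assume that $Z$ is exactly the set of cells outside $C$ which are adjacent to $C$. Treating the components of $T$ separately, we may also assume that $T$ is connected and $C\ne\emptyset$. Then $k=|Z|$ is $2$, $3$ or $4$. Now $T$ misses a row and a column, so after a reflection $C\subseteq\{1,2,3\}^2$. Inspecting the subsets of this block leaves two possibilities: either $C$ is a single cell of the middle row or column, or
\[
T\subseteq\{(i,j)\in D: i+j\le k+1\}.
\]
In both cases the bounds on $s_0$ and $d_0$ above give $s_0(T),d_0(T)\le2k-1$. Also $m(T)\le8,13,19$ for $k=2,3,4$ respectively.

Since $N-P\le11-s_0(T)$, we have
\[
s(T)\le s_0(T)+\frac{m(T)}{49}\big(11-s_0(T)\big),
\]
and the same holds with $d$ and $d_0$. So for $k=2,3,4$, both $s(T)$ and $d(T)$ are at most
\[
3+\tfrac{64}{49}<\tfrac{22}5,\qquad 5+\tfrac{78}{49}<\tfrac{33}5,\qquad 7+\tfrac{76}{49}<\tfrac{44}5
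\]
respectively.
\end{proof}

The resulting grid flow has divergence $\chi-\sigma$. Its total inflow and total outflow at an interior cell are each at most $11/5$. There are only finitely many patterns of charges, and we fix one grid flow for each pattern. Thus the grid flow is Borel in $(u,v)$.

\section{Construction of the fractional matching}\label{sec:lift}

We now prove Theorem \ref{thm:frac}. We first build a flow on cells, then lift it to points, and finally use the translations in $K$ to match what is left in each cell.

\subsection{Lifting the flows}

The functions $f_i$ of Theorem \ref{thm:flow} are constant on each cell. The \emph{slow flow} sends $f_i(p)/49$ from $p$ to $p+t_i$, for every cell $p$ and every $i$. Its divergence at $p$ is the number $\sigma$ belonging to the grid of $p$. Its inflow and outflow at every cell are less than $39/49<4/5$. So the sum of the slow flow and the grid flows has divergence $\chi$, and it uses only translations in $U\cup V$.

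A \emph{lift} of a step from $p$ to $p+t$ is a pair $(z,z+t)$ such that $z\in p\cap A\cap B$, and $z+t$ is a point of $B$ which is not filled. Say that the step \emph{crosses} if adding $t$ takes the representative of $p$ in $[0,7)^2$ out of $[0,7)^2$. Only steps of the slow flow cross, and both ends of a crossing step are boundary cells.

A step which does not cross takes $p\cap B$ onto $(p+t)\cap B$. It therefore has at least three lifts, where we use \eqref{eq:filled} if $p+t$ has a filled point. A crossing step has at least two lifts. These start at $O$ and $Y$ if the step is horizontal, and at $O$ and $X$ if it is vertical.

We divide the flow along each step equally among its lifts, with one exception. When a positive corner sends $1/2$ to each of its neighbors in Step 2, the vertical half is placed entirely on the lift starting at $X$. The horizontal half is placed entirely on the lift starting at $Y$. If the neighbor has a source, then the lift used does not end at an outlet of that source.

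The \emph{out-load} of a point of $A\cap B$ is the total weight of the lifts starting there. The \emph{in-load} of a point of $B$ is the total weight of the lifts ending there.

\begin{lemma}\label{lem:loads}
All out-loads and in-loads are less than $1$. If a cell has sources, then the in-loads of their outlets sum to less than $1$.
\end{lemma}

\begin{proof}
At an interior cell, the total inflow and outflow are each less than $11/5+4/5=3$. Every step involved is divided among at least three lifts, so the loads are less than $1$. Interior cells have no sources.

Let $p$ be a boundary cell. Consider first the slow flow together with the share of $p$ itself from Step 1. The slow flow has divergence $\sigma$, and the share raises the smaller of its inflow and outflow to the larger. So the combined inflow and outflow are both less than $0.8$, and they contribute less than $0.4$ to each load. If the share of a corner passes through $p$, it contributes at most $11/147<0.075$ to each load. This happens only when $p$ is a neighbor of a corner.

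It remains to add Step 2. There are four cases.
\begin{itemize}
\item At a corner, Step 2 contributes at most $1/2$ to each load.
\item At a neighbor of a corner, the inflow is either one exceptional half or an equally divided total of at most $3/2$. These do not occur together, because of the cancellation at the start of Step 2. The outflow is at most $1/2$. So Step 2 again contributes at most $1/2$ to each load.
\item At $(0,2)$ or $(2,0)$, the inflow is at most $7/4$ and the outflow is at most $1$. Step 2 contributes at most $7/12$ to each load.
\item At the midpoint of a side, there is only an outflow of at most $1$.
\end{itemize}
Since $0.4+0.075+1/2<1$ and $0.4+7/12<1$, all loads are less than $1$.

By Lemma \ref{lem:charges}(3), the only flow of Step 2 which enters a cell with a source is an exceptional half, and this avoids the outlets. If $p$ has one source, its two outlets therefore receive less than $0.8+2\cdot0.075<1$ in total. If $p$ has two sources, then it is a corner, and its total inflow is less than $0.8$.
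\end{proof}

\subsection{Completing the matching}

\begin{proof}[Proof of Theorem \ref{thm:frac}]
Give weight $1$ to the edge from each tip to its filled point, and give each lift the weight defined above.

Fix a cell $p$, and set aside its tips as vertices of $A$ and its filled point as a vertex of $B$. The \emph{residual capacity} of each remaining vertex is $1$ minus its load, where sources have load $0$. These capacities are positive by Lemma \ref{lem:loads}. The number of remaining vertices in $A$ minus the number in $B$ is $\chi(p)$. This is also the divergence of our flow at $p$, so the residual capacities have the same total on the two sides.

Suppose $p$ has $k\in\{1,2\}$ sources. By Lemma \ref{lem:loads}, their $k+1$ outlets have total residual capacity greater than $k$. We use the sources to fill the same fraction $\lambda<1$ of the residual capacity of each outlet. This is possible also when $k=2$: each of $X$ and $Y$ takes less than $1$ from its own source, and $O$ takes what is left of both.

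The vertices of $A$ which still have capacity are now the points of $p\cap A\cap B$. Those of $B$ are the points of $p\cap B$ which are not filled. Every pair of these differs by an element of $K$. Give each such pair the product of its two remaining capacities, divided by their common total. This defines a Borel fractional perfect matching $\tau$.

Each tip and its filled point form a component of $H_\tau$. All other vertices of a cell are within distance $4$ of each other in $H_\tau$. The slow flow is positive, so it joins these vertices to those of $p+t_i$ for every $i$. Since $\alpha$ and $\gamma$ are irrational, $t_1$ and $t_3$ generate a copy of $\Z^2$ in $\R^2/7\Z^2$. So all the other components have at least quadratic growth. Finally, no point of $A\cap B$ is a tip.
\end{proof}

This completes the proofs of Theorems \ref{thm:closed} and \ref{thm:half}.

\section{The lower bound}\label{sec:lower}

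We use a Fourier obstruction of the kind familiar from the theory of bounded remainder sets; see for example \cite{GL}. In this section $A$ and $B$ may be changed arbitrarily on their boundaries. Equidecomposable measurable plane sets have equal area, so our normalization loses nothing.

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Suppose that $A_1,\ldots,A_4$ partition $A$ and that the sets $A_i+x_i$ partition $B$. By Banach's theorem, Lebesgue measure extends to a translation invariant finitely additive measure on all subsets of $\R^2$; see \cite{TW}. Integrating $e^{-2\pi i\xi\cdot z}$ over the pieces and their translates against this measure gives
\begin{equation}\label{eq:obstruction}
\Big|\,|\widehat{\one_A}(\xi)|-|\widehat{\one_B}(\xi)|\,\Big|\le2\pi\cdot196\,\delta(\xi),\qquad\text{where }\delta(\xi)=\max_{i\le3}\|\xi\cdot(x_i-x_4)\| .
\end{equation}

There are $\xi_n$ with $|\xi_n|\to\infty$ and $\delta(\xi_n)=O(|\xi_n|^{-2})$. If the three differences $x_i-x_4$ do not span $\R^2$, take $\xi_n$ perpendicular to them. Otherwise, take $\xi_n$ in the lattice dual to two independent differences, and apply Dirichlet's approximation theorem to the third.

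Passing to a subsequence, we may assume that $2\pi R|\xi_n|\to\theta$ modulo $2\pi$. As $|\xi|\to\infty$ we have
\[
\widehat{\one_A}(\xi)=\frac{\sqrt R}{\pi}\,|\xi|^{-3/2}\big(\cos(2\pi R|\xi|-3\pi/4)+o(1)\big).
\]
Apply \eqref{eq:obstruction} at $m\xi_n$, using $\delta(m\xi_n)\le m\delta(\xi_n)$. For every integer $m\ge1$ we obtain
\[
b_n(m):=\frac{2\pi^2}{R}\,|\xi_n|^3\,m^4\,|\widehat{\one_B}(m\xi_n)|^2\ \longrightarrow\ v(m):=m(1-\sin2m\theta).
\]

Regard $b_n$ and $v$ as functions on $\Z$. Up to a constant factor, $b_n(m)$ is a product of two terms of the form $\sin^2(m\phi)$ or $m^2$. So $b_n$ is even and vanishes at $0$. It also satisfies a monic linear recurrence of order $9$ whose characteristic roots lie on the unit circle. Along a subsequence the coefficients of these recurrences converge. Thus the pointwise limit $b$ of the $b_n$ is an even function on $\Z$ which satisfies a recurrence of the same kind.

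The function $v$ also satisfies a linear recurrence with roots on the unit circle, and hence so does $b-v$. Such a recurrence can be run backwards. Since $b-v$ vanishes for $m\ge1$, it vanishes on all of $\Z$. But then $v$ is even, whereas $v(1)-v(-1)=2$.
\end{proof}

\end{document}
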